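\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algo}{Algorithm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hz}{\hat z}

\title{Variance Reduction for Sparse Matrix Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm that finds an $\epsilon$-approximate equilibrium of any zero-sum game $A\in[-1,1]^{m\times n}$ with $N$ nonzero entries in expected time
\[
\Ot\big(N+N^{3/4}\epsilon^{-1}+N^{4/5}(m+n)^{1/5}\epsilon^{-2/5}\big).
\]
Up to logarithms, this never exceeds the bound $\Ot(N+\sqrt{N(m+n)}\,\epsilon^{-1})$ of Carmon, Jin, Sidford and Tian. It is polynomially smaller unless their bound is already almost linear or the matrix is almost square and dense. For $\epsilon\le N^{-5/12}$ our runtime is $\Ot(N^{3/4}/\epsilon)$ whatever the dimensions and the sparsity pattern. Lowering either exponent in the middle term of our bound would improve on conjugate gradients for dense linear systems. The algorithm keeps most coordinates of the iterate implicit, and applies a ``friction'' under which few of them move at a time.
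\end{abstract}

\section{Introduction}

A matrix game is the problem
\[
\min_{x\in\Delta^n}\max_{y\in\Delta^m}y^\top Ax,\qquad A\in\R^{m\times n},
\]
where $\Delta^k$ is the probability simplex. It is the basic model of two-player competition and a canonical form of linear programming. We study the time needed to find $x,y$ with
\[
\mathrm{Gap}(x,y):=\max_i\,[Ax]_i-\min_j\,[A^\top y]_j\le\epsilon .
\]
In this introduction, $N=\nnz(A)$, $d=m+n$ and $\rho=\max_{ij}|A_{ij}|/\epsilon\ge1$. After deleting repeated zero rows and columns we have $d=O(N)$.

Carmon, Jin, Sidford and Tian~\cite[Theorem 1]{CJST19} use variance reduction to solve the problem in time
\begin{equation}\label{eq:old}
\Ot\big(N+\sqrt{Nd}\,\rho\big).
\end{equation}
For a dense square matrix the coefficient of $\rho$ is $N^{3/4}$. It grows as the same number of entries is spread over a larger matrix, and when $N=O(d)$ the bound is no better than that of exact gradient methods. We show that the coefficient $N^{3/4}$ is attainable for every matrix, at the price of a term of order $\rho^{2/5}$. Our runtime (Theorem~\ref{thm:main}) is
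\begin{equation}\label{eq:new}
\Ot\big(N+N^{3/4}\rho+N^{4/5}d^{1/5}\rho^{2/5}\big).
\end{equation}

\subsection{Our approach}

The method of~\cite{CJST19} computes $T$ exact gradients and takes about $\rho^2/T$ stochastic multiplicative-weights steps. Each step applies a sampled row and column at cost $O(d)$. We reduce this cost to $\Ot(\sqrt N)$.

Call a coordinate \emph{heavy} if its row or column has more than $\sqrt N$ nonzeros, and \emph{light} otherwise. There are $O(\sqrt N)$ heavy coordinates, so the only expensive part of a step is the effect of heavy coordinates on light ones. We leave this effect implicit and evaluate a light weight only when it is sampled. To sample, however, we must know all the weights up to a constant factor. Three components make this possible.

The first is a data structure that finds the light weights that have changed. Its cost scales with $\sqrt{Nk}$, where $k$ is roughly the number of such weights.

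The second is a modification of the dynamics that we call \emph{friction}. It removes energy from the system at a rate proportional to the squared speed of the light payoffs. Since the total energy is logarithmic, only about $(d+\rho^2)/T^2$ of these payoffs move appreciably between two exact gradients. Computing the true speed of one payoff would require many implicit weights, so friction acts on an explicitly stored proxy for them.

Friction can give the resulting strategy small negative entries. The third component is an outer loop that makes room for them, by keeping the product of each weight and its slack away from zero.

Together these give the runtime
\[
\Ot\Big(NT+\frac{\sqrt N\rho^2}{T}+\frac{\sqrt{Nd}\,\rho}{T^{3/2}}\Big),
\]
and the best choice of $T\ge1$ yields~\eqref{eq:new}.

\subsection{Method complexity compared with prior art}

\paragraph{Comparison with variance reduction.}
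Let $\kappa=\rho\sqrt{d/N}$, so that~\eqref{eq:old} is $\Ot(N+N\kappa)$. For $\kappa\le1$ both bounds are nearly linear, and the $\Ot(d\rho^2)$ methods of~\cite{GK95,CHW12} can be faster still. For $\kappa\ge1$ we improve~\eqref{eq:old} by the factor
\[
\min\big\{\kappa^{3/5},\ (d^2/N)^{1/4}\big\}.
\]
For example, when $N=O(d)$ and $\rho=\sqrt N$, the runtime drops from $N^{3/2}$ to $N^{5/4}$. Coordinate methods~\cite{CJST20} replace $d$ in~\eqref{eq:old} by the largest number of nonzeros in a row or column, or by a numerical version of this quantity. A single dense row of unit entries can remove that gain, whereas~\eqref{eq:new} does not depend on where the entries lie.

\paragraph{Comparison with matrix-vector methods.}
Mirror-prox and dual extrapolation~\cite{Nem04,Nes07} use $\Ot(\rho)$ matrix-vector products. Karmarkar, O'Carroll and Sidford~\cite{KOS26} reduce this to $\Ot(\rho^{2/3})$, which is nearly optimal in high dimension for deterministic~\cite{KS24} and randomized~\cite{WF26} methods. For $\rho\le N^{5/12}$, our whole runtime is that of $\Ot(\rho^{2/5})$ products. The lower bounds do not apply because we read individual entries.

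\paragraph{Comparison with ball acceleration and interior point methods.}
For $m\ge n$, Carmon, Jambulapati, Jin and Sidford~\cite{CJJS24} find a strategy for one player in time $\Ot(mn+m(n\rho)^{2/3}+n\rho^2)$. At $\rho=\sqrt m$ this is $m^{4/3}n^{2/3}$, while~\eqref{eq:new} gives both strategies in time $\Ot(m^{5/4}n^{3/4})$ even for dense $A$. Interior point methods run in time $\Ot(mn+\min\{m,n\}^{2.5})$~\cite{BLL21} or in current matrix multiplication time~\cite{CLS19}, and remain preferable at very high accuracy.

\subsection{Limitations}

We do not improve~\eqref{eq:old} for dense square matrices. Proposition~\ref{prop:cg} shows that a polynomial improvement there would carry over to dense linear systems. The natural target is thus $\Ot(N+N^{3/4}\rho)$. We reach it when $\rho\ge N^{1/12}d^{1/3}$ or $\rho\le\sqrt{N/d}$, and we do not know whether the third term of~\eqref{eq:new} can be removed in between. We treat only $\ell_1$-$\ell_1$ games, and we do not optimize logarithmic factors.

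\subsection{Related work}

Our bilinear steps use the centered estimators of~\cite{CJST19}, in the ``sampling from the sum'' form of~\cite{CJST20}. Averaging with a reference point at random times is in the spirit of Alacaoglu and Malitsky~\cite{AM22}. From~\cite{CJJS24} we take the maintenance of a matrix-vector product over dyadic scales, and the use of rejection sampling to keep the iterates independent of the data structure. Heavy-hitter sketches maintain slacks in~\cite{BLSS20}. Our sketch combines random signs~\cite{CCF04}, tree search~\cite{CM05}, and an inner product estimator that reads the largest entries exactly~\cite{GS18}. A friction step resembles a randomized Kaczmarz step~\cite{SV09}, and the invariant of our outer loop resembles the wide neighborhood of interior point methods~\cite{MTY93}.

\subsection{Paper outline}

Section~\ref{sec:notation} fixes notation. Section~\ref{sec:framework} reduces the problem to an oracle and implements the oracle by a random process in continuous time. Section~\ref{sec:sim} simulates this process efficiently, and Section~\ref{sec:games} derives~\eqref{eq:new}.

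\section{Notation}\label{sec:notation}

\paragraph{Problem setup.}
In Sections~\ref{sec:framework} and~\ref{sec:sim} we fix a skew-symmetric $J\in\R^{d\times d}$ with no zero row and with $\|J\|_{\max}:=\max_{ij}|J_{ij}|\le1$. We seek $\zeta\in\Delta^d$ with $J\zeta\le\epsilon\one$. There $N=\nnz(J)$, and $\nu_i\ge1$ is the number of nonzeros in row $i$. The heavy and light coordinates are
\[
\cH=\{i:\nu_i>\sqrt N\},\qquad \cL=[d]\setminus\cH ,
\]
so $|\cH|\le\sqrt N$. We define $w\in\Delta^d$ by
\begin{equation}\label{eq:w}
w_i=\frac12\Big(\frac{\nu_i}N+\frac1d\Big),\qquad\text{so that}\qquad w_i\ge\frac1{2d}\quad\text{and}\quad w_i^2\ge\frac{\nu_i}{Nd}.
\end{equation}

\paragraph{Conventions.}
Inequalities, products and elementary functions of vectors are taken entrywise. For an interval $I$ we write $|I|$ for its length and $\Delta_If$ for the increment of $f$ over it. The notation $\Ot$ hides polylogarithmic factors in the dimensions and the inverse relative accuracy. Real arithmetic, $\exp$, $\log$, and drawing a uniform random number have unit cost.

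\section{Variance reduction with friction}\label{sec:framework}

\subsection{The outer loop with a doubling oracle}

\begin{definition}\label{def:step}
Let $B$ be skew-symmetric with the same support as $J$. A vector $Y\in\R^d$ is a \emph{doubling step} for $B$ if, for every $i$,
\begin{enumerate}
\item $Y_i\ge-w_i/2$ and $[BY]_i\le1/2$, and
\item $Y_i\ge3w_i$ or $[BY]_i\le-3$.
\end{enumerate}
\end{definition}

\begin{algo}[outer loop]\label{alg:outer}
Set $\zeta_0=w$. For $k=0,\dots,K-1$, let
\[
s_k=(k+2)\one-J\zeta_k,\qquad D_k=\mathrm{diag}(s_k)^{-1},\qquad B_k=2^kD_kJD_k,
\]
find a doubling step $Y_k$ for $B_k$, and set $\zeta_{k+1}=\zeta_k+2^kD_kY_k$. Return $\zeta=\zeta_K/\|\zeta_K\|_1$.
\end{algo}

\begin{proposition}\label{prop:outer}
In Algorithm~\ref{alg:outer}, $\|B_k\|_{\max}\le2^k$ for all $k$. The output lies in $\Delta^d$ and satisfies $J\zeta\le(K+2)^22^{-K}\one$.
\end{proposition}

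\begin{proof}
Define $s_K$ by the same formula. We show by induction that $s_k\ge\one$ and $\zeta_ks_k\ge2^kw$. This holds for $k=0$ because $Jw\le\one$. For the inductive step,
\[
s_{k+1}=\one+s_k(\one-B_kY_k)\ge\one,\qquad \zeta_{k+1}s_k\ge2^k(w+Y_k)>0 .
\]
Therefore $\zeta_{k+1}s_{k+1}\ge2^k(w+Y_k)(\one-B_kY_k)$. In coordinate $i$ the last two factors are at least $w_i/2$ and $1/2$, and either the first is at least $4w_i$ or the second is at least $4$. This completes the induction, and $s_k\ge\one$ gives the bound on $B_k$.

By skew-symmetry, $(K+2)\|\zeta_K\|_1=\langle\zeta_K,s_K\rangle\ge2^K$. Also $J\zeta_K\le(K+2)\one$. Dividing the two bounds finishes the proof.
\end{proof}

\subsection{Implementation of the doubling oracle}\label{ssec:inner}

Suppose $\|B\|_{\max}\le M$ with $M\ge1$. For a sufficiently large absolute constant $C_0$, set
\begin{gather*}
\ell=\lceil C_0\log(2dM)\rceil,\qquad G=192\ell B,\qquad\Gamma=192\ell M,\qquad E=10^4\ell,\qquad c_i=\frac{w_i}{32\ell},\\
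R_0=2E\Gamma^2+64\ell d,\qquad T=1+2\sqrt E\,\Gamma N^{-1/4}+\big(\Gamma\sqrt{d/N}\big)^{2/5},\qquad Q=T\sqrt N .
\end{gather*}
Thus $\|G\|_{\max}\le\Gamma$ and
\begin{equation}\label{eq:params}
QT\ge4E\Gamma^2,\qquad Q\ge\Gamma,\qquad R_0\ge2E\Gamma^2,\qquad R_0\ge1/c_i .
\end{equation}
Write $G=G'+G''$, where $G''$ keeps the entries with a light row and a heavy column. Every column of $G'$ has at most $\sqrt N$ nonzeros.

The process runs over times $t\in[0,1]$. Its state includes an iterate $z\in\R^d_{>0}$, a reference point $\hz\in\R^d_{>0}$, and a proxy $u\in\R^{\cL}_{>0}$. We write $v=(z_\cH,u)\in\R^d$, so an update to $v$ is an update to $z_\cH$ and $u$. Let
\[
Z(t)=\int_0^tz,\qquad V(t)=\int_0^tv,\qquad g=GV .
\]
For light $i$ define
\[
R_i=R_0+\frac{|g_i|}{c_i},\qquad p_i=\frac{[Gv]_i}{R_i},\qquad P_i=c_i\,\mathrm{sign}(g_i)\log\Big(1+\frac{|g_i|}{c_iR_0}\Big),
\]
and for heavy $i$ let $p_i=P_i=0$. Since $\dot g=Gv$, we have $P(t)=\int_0^tp$.

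\begin{algo}[inner process]\label{alg:inner}
Start from $z=\hz=w$, $u=w_\cL$ and $Z^+=Z^-=0$. Between events, $\hz$ and $u$ are constant and
\[
\tfrac{\mathrm d}{\mathrm dt}\log z=G'\hz+G''z .
\]
The following events occur at the stated rates.
\begin{itemize}
\item \emph{Column event $j\in[d]$, rate $Q(z_j+\hz_j)$.} Let $\delta=\frac{z_j-\hz_j}{Q(z_j+\hz_j)}$. Add $\delta\,G'_{:j}$ to $\log z$, and add $\max\{\delta,0\}$ to $Z^+_j$.
\item \emph{Friction event $i\in\cL$, rate $1$.} Add $p_iG_{:i}$ to $\log v$.
\item \emph{Reset, rate $T$.} Replace both $z$ and $\hz$ by $\sqrt{z\hz}$.
\item \emph{Boost, rate $150\ell$.} Multiply by $e$ every $z_i\le w_i$ and every $\hz_i\le w_i$.
\end{itemize}
Resets and boosts cut $[0,1]$ into \emph{epochs}, on each of which $\hz$ is constant. For each epoch $S$ and each $j$, draw $n_{S,j}=\lceil(Q\hz_j+16\ell)|S|\rceil$ independent uniform times in $S$. For each of these times $t$, add $\frac{|S|}{n_{S,j}}\min\{z_j(t),\hz_j\}$ to $Z_j^-$. Return
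\[
Y=16\big(Z^-+Z^++P(1)\big).
\]
\end{algo}

The vector $Z^-+Z^+$ is a nonnegative estimate of $Z(1)$, whose light coordinates we cannot afford to compute. The samples that define $Z^-$ do not influence the process.

The analysis uses the energy $\Phi$ and the two dissipation rates
\[
\Phi=\|z\|_1+\|\hz\|_1+\|u\|_1,\qquad h=\big\|\sqrt z-\sqrt{\hz}\big\|_2^2,\qquad f=\sum_{i\in\cL}R_ip_i^2 .
\]
Let $\Psi(t)=\Phi(t)+\frac12\int_0^t(Th+f)$. We call the trajectory \emph{calm} if $\Psi<E$ throughout $[0,1]$. In the analysis we stop the process at the first time $\sigma$ with $\Psi\ge E$, and put $\sigma=1$ if there is none. Before $\sigma$ all rates are bounded. By~\eqref{eq:params}, column and friction events then change each logarithm by at most $1$, because $\Gamma|\delta|\le\Gamma/Q$ and $\Gamma|p_i|\le\Gamma^2E/R_0$. We also note that
\begin{equation}\label{eq:hell}
\sum_j\frac{(z_j-\hz_j)^2}{z_j+\hz_j}\le2h\qquad\text{and}\qquad\|z-\hz\|_1^2\le2\Phi h .
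\end{equation}
Appendix~\ref{app} lists the standard facts about jump processes that we use.

\begin{lemma}\label{lem:calm}
The trajectory is calm with probability at least $0.94$.
\end{lemma}

\begin{proof}
We bound the drift of $\Phi$ before $\sigma$, using $e^a\le1+a+a^2$ for $|a|\le1$.

The flow and the first-order terms of the column events contribute
\[
z^\top\big(G'\hz+G''z+G'(z-\hz)\big)=z^\top Gz=0 .
\]
By~\eqref{eq:hell} and~\eqref{eq:params}, the second-order terms of the column events contribute at most $2E\Gamma^2h/Q\le Th/2$. A reset lowers $\Phi$ by exactly $h$, so resets contribute $-Th$.

By skew-symmetry, $v^\top G_{:i}=-[Gv]_i=-R_ip_i$. Friction event $i$ therefore changes $\Phi$ by at most $-R_ip_i^2+E\Gamma^2p_i^2\le-R_ip_i^2/2$, and friction contributes at most $-f/2$.

A boost raises $\Phi$ by at most $2(e-1)$, so boosts contribute at most $516\ell$.

Hence $\mathbb E\,\Psi(\sigma)\le3+516\ell$. Markov's inequality gives the claim.
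\end{proof}

\begin{proposition}\label{prop:inner}
With probability at least $0.9$, the trajectory is calm and $Y$ is a doubling step for $B$.
\end{proposition}

\begin{proof}
Each estimate below fails, on a calm trajectory, with probability $O(e^{-\ell})$ per coordinate. We conclude by a union bound and Lemma~\ref{lem:calm}.

\emph{Payoffs.} Let $\Theta_i=\log z_i+\log\hz_i$ for heavy $i$, and $\Theta_i=\log z_i+\log\hz_i+\log u_i$ for light $i$. Resets preserve $\Theta_i$. The flow and the column events give it drift $[Gz]_i$, and friction gives it drift $[Gp]_i$. Thus
\[
\Theta_i(t)-\Theta_i(0)=[G(Z+P)]_i+b_i+\mathcal M_i ,
\]
where $b_i$ counts the boosts applied to $z_i$ and $\hz_i$, and $\mathcal M_i$ is a compensated sum of jumps of size at most $1$. Up to time $\sigma$, the predictable variation of $\mathcal M_i$ is at most
\[
\int\Big(\frac{2\Gamma^2h}Q+\frac{\Gamma^2f}{R_0}\Big)\le\frac1{2E}\int(Th+f)\le1 .
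\]
So $\mathcal M_i\ge-\ell$ by~\eqref{eq:bern}. On a calm trajectory $\Theta_i(1)-\Theta_i(0)\le3\log(2dE)\le3\ell$. At time $1$ we get
\begin{equation}\label{eq:payoff}
[G(Z+P)]_i\le4\ell-b_i .
\end{equation}

\emph{Estimating $Z$.} The compensator of $Z^+$ is $\int(z-\hz)_+$. The process $[GZ^+]_i$ has jumps at most $\Gamma/Q\le1$ and predictable variation at most $2\Gamma^2\int h/Q\le1$. By~\eqref{eq:bern}, it exceeds its compensator by at most $\ell$.

Next, condition on a calm trajectory. Then $Z^-$ has mean $\int\min\{z,\hz\}$, and $[GZ^-]_i$ is a sum of independent terms. Each term lies in an interval of length $\Gamma/Q\le1$, since $|S|\hz_j/n_{S,j}\le1/Q$. As $\hz_j$ is constant on $S$, the total variance is at most
\[
\Gamma^2\sum_{S,j}\frac{|S|}{n_{S,j}}\int_S(\hz_j-z_j)_+^2\le\frac{\Gamma^2}Q\int\sum_j\frac{(\hz_j-z_j)_+^2}{\hz_j}\le\frac{4\Gamma^2}Q\int h\le2 .
\]
So $[GZ^-]_i$ also exceeds its mean by at most $\ell$. Since $z=\min\{z,\hz\}+(z-\hz)_+$, these two bounds and~\eqref{eq:payoff} give
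\begin{equation}\label{eq:BY}
[BY]_i=\frac{[G(Z^-+Z^++P)]_i}{12\ell}\le\frac12-\frac{b_i}{12\ell}.
\end{equation}
On a calm trajectory $|g_i|\le\Gamma E$, so $|P_i|\le c_i\log(1+\Gamma E)\le w_i/32$. Hence $Y_i\ge16Z_i^--w_i/2$, and the first condition of Definition~\ref{def:step} holds.

\emph{The alternative.} Let $\mu_i$ be the measure of the set of times at which $\min\{z_i,\hz_i\}\le w_i$. The number of boost events at such times has compensator $150\ell\mu_i$. If $\mu_i\ge1/2$, then~\eqref{eq:count} gives $b_i\ge44\ell$, and~\eqref{eq:BY} gives $[BY]_i\le-3$.

If $\mu_i<1/2$, condition on the trajectory and replace $\min\{z_i,\hz_i\}$ by $\min\{z_i,\hz_i,w_i\}$ in the definition of $Z_i^-$. The result is a lower bound on $Z_i^-$. It is a sum of independent terms in $[0,w_i/(16\ell)]$, with total mean at least $w_i/2$. By the Chernoff bound, $Z_i^-\ge w_i/4$ except with probability $e^{-\ell}$, and then $Y_i\ge3w_i$.
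\end{proof}

\section{Efficient simulation}\label{sec:sim}

We now simulate Algorithm~\ref{alg:inner} in time $\Ot(NT)$. The main task is to maintain $G''Z$ to constant additive error. In this section we write $U=V_\cL=\int u$, so that
\begin{equation}\label{eq:split}
g_\cL=[G''Z]_\cL+G_{\cL\cL}U .
\end{equation}

\subsection{Few coordinates move}

For light $i$ and an interval $I$, let $F_i(I)=\int_IR_ip_i^2$. On a calm trajectory, $\sum_iF_i([0,1])\le2E$.

\begin{lemma}\label{lem:few}
A calm trajectory has the following properties.
\begin{enumerate}
\item[(a)] $\sum_{i\in\cL}\nu_iR_i(t)=\Ot(NR_0)$ for all $t$.
\item[(b)] $\sum_{i\in\cL}\int_0^1|\dot g_i|=\Ot(\sqrt{NR_0})$.
\item[(c)] For every $i\in\cL$, every $W=[t_0,t_1]$, and every family of disjoint intervals $I\subseteq W$,
\[
\sum_I\min\{1,(\Delta_Ig_i)^2\}\le3R_i(t_0)\,|W|\,F_i(W).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\dot g_i=R_ip_i$, we have $|\frac{\mathrm d}{\mathrm dt}\sqrt{R_i}|\le\sqrt{R_i}\,|p_i|/(2c_i)$ almost everywhere. By Cauchy--Schwarz,
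\begin{equation}\label{eq:Rgrowth}
\max_{t\in W}R_i(t)\le2R_i(t_0)+|W|F_i(W)/c_i^2 .
\end{equation}
Take $W=[0,1]$, multiply by $\nu_i$, and sum. By~\eqref{eq:w}, $\nu_i/c_i^2\le(32\ell)^2Nd$. The sum is therefore at most $2NR_0+2E(32\ell)^2Nd$, which gives (a). The quantity in (b) is at most $(\int\sum_iR_i)^{1/2}(\int f)^{1/2}$, so (b) follows from (a).

For (c), let $\lambda=\int_W|\dot g_i|$ and $\beta=R_i(t_0)|W|F_i(W)$. The left side of (c) is at most $\min\{\lambda,\lambda^2\}$. By Cauchy--Schwarz, \eqref{eq:Rgrowth} and $1/c_i\le R_i(t_0)$,
\[
\lambda^2\le|W|F_i(W)\max_{t\in W}R_i(t)\le2\beta+\beta^2 .
\]
If $\beta\le1$ then $\lambda^2\le3\beta$, and otherwise $\lambda\le\sqrt3\beta$.
\end{proof}

\subsection{Finding the coordinates that move}

\begin{lemma}\label{lem:ds}
Let $C\in\R^{r\times\cH}$ satisfy $r\le d$ and $\|C\|_{\max}\le\Gamma$, and let $a\in\R^r$. After $\Ot(r+\nnz(C))$ preprocessing time we can answer the following query. It consists of $x\in\R^\cH$, a scalar $\tau$, and a sparse vector $o\in\R^r$, all independent of the randomness of the data structure. Let
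\[
y=Cx+\tau a+o,\qquad k=\sum_i\min\{1,y_i^2\}.
\]
With probability $1-\mathrm{poly}(d\ell)e^{-\ell}$, the answer is a sparse vector $\tilde y$ with $\|\tilde y-y\|_\infty\le1/\ell$, found in time
\[
\Ot\Big(1+|\cH|+\nnz(o)+k+\Gamma\|x\|_1\sqrt{(1+k)\,\nnz(C)}\Big).
\]
\end{lemma}

\begin{proof}
\emph{Preprocessing.} Place the rows at the leaves of a balanced binary tree, and identify each node with its set $S$ of rows. Let $N_S$ be the number of nonzeros of $C$ in those rows. Draw $2\ell$ independent uniform sign vectors $\xi\in\{\pm1\}^r$. For each $\xi$ and $S$, store $\sum_{i\in S}\xi_ia_i$ and the sparse vector $\phi=\sum_{i\in S}\xi_iC_{i:}$, sorted both by index and by magnitude. Hoeffding's inequality, applied to each entry, gives $\|\phi\|_2^2\le2\ell\Gamma^2N_S$.

\emph{Evaluating a node.} Given a query, compute the nonzero sums $\sum_{i\in S}\xi_io_i$, and prepare to sample $j$ with probability $|x_j|/\|x\|_1$. To estimate $\sum_{i\in S}\xi_iy_i$ it remains to estimate $\langle\phi,x\rangle$. Let $q=\lceil\ell^2\|\phi\|_2\|x\|_1\rceil$; if $q=0$ the inner product is zero. Compute exactly the contribution of the $q$ largest entries of $\phi$. Let $\phi'$ be the remainder, so $\|\phi'\|_\infty\le\|\phi\|_2/\sqrt q$. Estimate $\langle\phi',x\rangle$ by the average of $q$ independent samples of $\|x\|_1\mathrm{sign}(x_j)\phi'_j$. By Hoeffding's inequality, the error is at most $\sqrt{2\ell}\,\|\phi\|_2\|x\|_1/q\le1/(4\ell)$. Evaluating a node for all $\xi$ costs $\Ot(1+\Gamma\|x\|_1\sqrt{N_S})$.

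\emph{Search.} Call a node \emph{active} if one of its estimates has magnitude at least $1/(2\ell)$. Evaluate the root, and then the children of every active node. At each active leaf that is reached, the estimate determines $y_i$ to within $1/(4\ell)$. Report these values, and zero elsewhere.

Suppose $|y_i|\ge1/\ell$ and $i\in S$. Conditioning on the other signs shows that $|\sum_{i'\in S}\xi_{i'}y_{i'}|\ge1/\ell$ with probability at least $1/2$ for each $\xi$. So $S$ is active except with probability $2^{-2\ell}$, and the answer is correct.

Conversely, an active node has a signed sum of magnitude at least $1/(4\ell)$. By Hoeffding's inequality, all its signed sums have magnitude at most $\sqrt{2\ell}\,\|y_S\|_2$. Hence $\sum_{i\in S}\min\{1,y_i^2\}\ge1/(32\ell^3)$. The nodes at one depth are disjoint, so we evaluate $\Ot(1+k)$ of them, and their values $N_S$ sum to at most $\nnz(C)$. Cauchy--Schwarz gives the time bound, and a union bound gives the probability.
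\end{proof}

\subsection{Full simulation and complexity analysis}

\begin{proposition}\label{prop:sim}
If $\|B\|_{\max}\le M$, a doubling step for $B$ can be found in expected time
\[
\Ot(NT)=\Ot\big(N+N^{3/4}M+N^{4/5}d^{1/5}M^{2/5}\big).
\]
\end{proposition}

\begin{proof}
We show that, with probability at least $1/2$, we can run Algorithm~\ref{alg:inner} in time $\Ot(NT)$ and obtain a doubling step. Definition~\ref{def:step} can be checked in time $O(N)$, so we may abort at the time limit and repeat until we succeed. We use throughout that $Q\sqrt N=NT$ and $\Gamma\le Q$.

\paragraph{Representing the state.}
Write $\log z=G''Z+\theta$. Between events, $\theta$ is affine with slope $G'\hz$, which is constant on each epoch. Also $\log z_\cH=\theta_\cH$, and $u$ is piecewise constant. For each $i$ we store $\theta_i,v_i,V_i$ at the last time that coordinate was touched. Their current values then follow in closed form in time $O(1)$. Since $Z_\cH=V_\cH$, we can evaluate any $z_i$ or $p_i$ exactly in time $O(\min\{\nu_i,\sqrt N\})$.

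We draw the reset and boost times at the start. We cut the epochs at the multiples of $1/T$ and call the resulting intervals \emph{windows}. There are $\Ot(T)$ windows in expectation. At the start of each one we compute the whole state, including all $R_i$, in time $\Ot(N)$.

\paragraph{Tracking $G''Z$.}
Bisect each window recursively until the pieces have length at most $1/(\Gamma E)$. Call all intervals of this recursion \emph{dyadic}. There are $\Ot(\Gamma+T)$ of them, at no more than $\ell$ depths.

In parallel with the process we generate a sampled version $\widetilde U$ of $U$: for each light $j$, add $1/Q$ to $\widetilde U_j$ at rate $Qu_j$. These samples do not influence the process.

At the start $t_0$ of a window, divide the light rows into classes
\[
\mathcal C_\alpha=\{i\in\cL:2^\alpha R_0\le R_i(t_0)<2^{\alpha+1}R_0\},\qquad\alpha=0,1,\dots
\]
On a calm trajectory there are at most $\ell$ classes. For each class, build the structure of Lemma~\ref{lem:ds} on its rows, with $C=G_{\mathcal C_\alpha\cH}$ and $a=C\hz_\cH$. At the end of each dyadic interval $I$ of the window, query it with
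\[
x_I=\int_I(z-\hz)_\cH,\qquad\tau=|I|,\qquad o=G_{\mathcal C_\alpha\cL}\,\Delta_I\widetilde U .
\]
On the rows of the class, \eqref{eq:split} shows that the queried vector is
\begin{equation}\label{eq:query}
y=\Delta_I(G''Z)+o=\Delta_Ig+\eta_I,\qquad\text{where}\quad\eta_I=G_{\cL\cL}\,\Delta_I(\widetilde U-U).
\end{equation}
Thus the sparse vector $\tilde y-o$ approximates $\Delta_I(G''Z)$ to within $1/\ell$.

The part of the window up to the end of the last completed dyadic interval is a union of at most $\ell$ dyadic intervals. We maintain $G''Z(t_0)$ plus the sum of their answers, adding and removing each answer at most once. Over a shortest dyadic interval, $G''Z$ moves by at most $1$ in each coordinate. So we know $G''Z$ to within $2$ at all times.

\paragraph{Generating column events.}
We keep a copy of each $\theta_i$, and refresh it whenever the coordinate is touched or has drifted by $1$. The latter times are kept in a priority queue. Together with the estimate of $G''Z$, this gives a piecewise constant vector $\bar z$ with $z\le\bar z\le e^6z$. Using a binary tree of rates, we propose column event $j$ at rate $Q(\bar z_j+\hz_j)$. We then evaluate $z_j$ exactly and accept with probability $(z_j+\hz_j)/(\bar z_j+\hz_j)$.

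To justify the use of Lemma~\ref{lem:ds}, realize Algorithm~\ref{alg:inner} with unit Poisson point processes $\Pi_j$ on $[0,1]\times\R_{\ge0}$. A point $(t,r)\in\Pi_j$ triggers column event $j$ if $r\le Q(z_j+\hz_j)$ just before time $t$. This defines the trajectory, and with $\widetilde U$ all the queries, independently of the randomness of the data structures. The simulation inspects the points with $r\le Q(\bar z_j+\hz_j)$. By induction over time, it follows the same trajectory as long as all answers are correct. There are $\mathrm{poly}(dM)$ queries, so for large $C_0$ the conclusion of Lemma~\ref{lem:ds} holds for all of them with probability at least $0.99$.

\paragraph{Cost outside the queries.}
Before time $\sigma$, the expected costs are as follows.
\begin{itemize}
\item Window starts and preprocessing cost $\Ot(NT)$.
\item There are $O(QE)$ proposals and increments of $\widetilde U$. Each costs $\Ot(\sqrt N)$, including its share of forming and reading the vectors $o$.
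\item Friction event $i$ has rate $1$ and costs $\Ot(\nu_i)$, for a total of $\Ot(N)$.
\item The number of refreshes due to drift is at most $\int\|G'\hz\|_1\le\sqrt N\,\Gamma E$.
\item The samples for $Z^-$ cost $\Ot\big(\sum_{S,j}n_{S,j}\min\{\nu_j,\sqrt N\}\big)=\Ot(NT+Q\sqrt N)$.
\item Forming and reading the vectors $x_I$ costs $\Ot((\Gamma+T)\sqrt N)$.
\end{itemize}
Each of these is $\Ot(NT)$.

\paragraph{Cost of the queries.}
Condition on a calm trajectory. Fix a depth and a class index $\alpha$. All sums below run over the dyadic intervals $I$ of that depth in all windows. These intervals are disjoint and have length at most $1/T$. Let $k_I$ be the value of $k$ in the query for $I$ and $\alpha$.

By Lemma~\ref{lem:few}(a), in every window
\begin{equation}\label{eq:size}
\nnz(C)\le\sum_{i\in\mathcal C_\alpha}\nu_i=\Ot(2^{-\alpha}N).
\end{equation}
By Cauchy--Schwarz and~\eqref{eq:hell},
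\begin{equation}\label{eq:xI}
\sum_I\|x_I\|_1^2\le\frac1T\int_0^1\|z-\hz\|_1^2\le\frac{4E^2}{T^2},\qquad\text{and also}\qquad\sum_I\|x_I\|_1\le E .
\end{equation}
Given the trajectory, the variables $Q\Delta_I\widetilde U_j$ are independent and Poisson with means $Q\Delta_IU_j$. A light column has squared norm at most $\Gamma^2\sqrt N$, so
\[
\mathbb E\sum_I\|\eta_I\|_2^2\le\frac{\Gamma^2\sqrt N\,E}{Q}=\frac{E\Gamma^2}T\le\frac{R_0}T .
\]
By Markov's inequality, with probability at least $0.99$ we have $\sum_I\|\eta_I\|_2^2=\Ot(\Gamma^2/T)$ at all depths simultaneously.

From~\eqref{eq:query}, $\min\{1,y_i^2\}\le2\min\{1,(\Delta_Ig_i)^2\}+2[\eta_I]_i^2$. Lemma~\ref{lem:few}(c), summed over rows and windows, and Lemma~\ref{lem:few}(b) now give, respectively,
\begin{equation}\label{eq:k}
\sum_Ik_I=\Ot\Big(\frac{2^\alpha R_0}T\Big)\qquad\text{and}\qquad\sum_Ik_I=\Ot\Big(\sqrt{NR_0}+\frac{\Gamma^2}T\Big).
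\end{equation}
Since $R_0=\Ot(d+\Gamma^2)$, the second bound is $\Ot(NT)$. This accounts for the term $k$ in Lemma~\ref{lem:ds}. For the last term, combine~\eqref{eq:size}, \eqref{eq:xI}, the first bound in~\eqref{eq:k}, and Cauchy--Schwarz. The factors $2^\alpha$ cancel, and we get
\[
\sum_I\Gamma\|x_I\|_1\sqrt{(1+k_I)\,\nnz(C)}=\Ot\Big(\Gamma\sqrt N+\frac{\Gamma\sqrt{NR_0}}{T^{3/2}}\Big)=\Ot\Big(\Gamma\sqrt N+\frac{\Gamma\sqrt{Nd}}{T^{3/2}}+\frac{\Gamma^2\sqrt N}{T^{3/2}}\Big).
\]
Because $T^{5/2}\ge\Gamma\sqrt{d/N}$ and $T^2\sqrt N\ge\Gamma^2$, this is $\Ot(NT)$. Summing over depths and classes costs a factor $\ell^2$.

Finally, apply Markov's inequality to the expected costs above and combine with Proposition~\ref{prop:inner}. With probability at least $1/2$, the simulation returns a doubling step within time $\Ot(NT)$.
\end{proof}

\section{Application to matrix games}\label{sec:games}

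\subsection{Runtime bound}

\begin{theorem}\label{thm:main}
Let $A\in\R^{m\times n}$ have $N$ nonzero entries, with $m+n=O(N)$. Let $L=\|A\|_{\max}$ and $0<\epsilon\le L$. There is a randomized algorithm that always outputs $x\in\Delta^n$ and $y\in\Delta^m$ with $\mathrm{Gap}(x,y)\le\epsilon$, and runs in expected time
\[
\Ot\Big(N+N^{3/4}\,\frac L\epsilon+N^{4/5}(m+n)^{1/5}\Big(\frac L\epsilon\Big)^{2/5}\Big).
\]
\end{theorem}

\begin{proof}
Scale so that $L=1$. We use a sparse form of Dantzig's symmetrization~\cite{Dan51}. For $\zeta=(x,y,\alpha,\beta,\tau)\in\R^n\times\R^m\times\R^3$, define $J$ by
\[
2J\zeta=\big(-A^\top y+(\tau-\beta)\one,\ \ Ax+(2\alpha-\tau)\one,\ \ \beta-2\one^\top y,\ \ \one^\top x-\alpha,\ \ \one^\top y-\one^\top x\big).
\]
This matrix is skew-symmetric, has dimension $m+n+3$ and $O(N)$ nonzeros, has no zero row, and satisfies $\|J\|_{\max}\le1$.

Let $\eta=\epsilon/400$, and run Algorithm~\ref{alg:outer} with the least $K$ such that $2(K+2)^22^{-K}\le\eta$. Then $2^K=\Ot(1/\epsilon)$. By Propositions~\ref{prop:outer} and~\ref{prop:sim}, within the stated expected time we obtain a probability vector $\zeta$ with $2J\zeta\le\eta\one$.

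Let $a=\|x\|_1$, $b=\|y\|_1$ and $\bar A=A+2\cdot\one\one^\top$, whose entries lie in $[1,3]$. The inequalities $2J\zeta\le\eta\one$ imply
\[
\bar Ax\le(\tau+3\eta)\one,\qquad\bar A^\top y\ge(\tau-2\eta)\one,\qquad b\le a+\eta .
\]
Hence $\tau\le3b+2\eta$ and $a\le\tau+3\eta\le3b+5\eta$. We also have $\beta\le2b+\eta$ and $2\alpha\le\tau+a+\eta\le6b+8\eta$. Adding these bounds gives $1=\|\zeta\|_1\le12b+12\eta$, and so $a,b\ge1/16$. Shifting all entries of $A$ does not change the gap. Using $\tau\le1$, we conclude that
\[
\mathrm{Gap}\Big(\frac xa,\frac yb\Big)\le\frac{\tau+3\eta}a-\frac{\tau-2\eta}b=\frac{\tau(b-a)}{ab}+\frac{3\eta}a+\frac{2\eta}b\le336\eta\le\epsilon .\qedhere
\]
\end{proof}

\subsection{The term $N^{3/4}L/\epsilon$ and linear systems}

\begin{proposition}\label{prop:cg}
Suppose that games with at most $N$ entries and $L/\epsilon\le\rho$ can be solved in time $\mathcal T(N,\rho)$. Let $C\in\R^{n\times n}$ have singular values in $[1/\kappa,1]$. Then, with high probability, $Cx=b$ can be solved to relative error $\delta$ in time
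\[
\Ot\Big(n^2+\mathcal T\big(O(n^2),\,O(\kappa\sqrt{n\log n})\big)\Big)\cdot\log(2\kappa/\delta).
\]
\end{proposition}

\begin{proof}
Pad $C$ with an identity block so that $n$ is a power of two. Multiply the system on the left by a random sign diagonal and then by the orthogonal Hadamard matrix~\cite{AC09}. The columns of $C$ have norm at most $1$, so by Hoeffding's inequality we now have $\|C\|_{\max}=O(\sqrt{\log n/n})$ with high probability.

By rescaling and iterative refinement, it suffices to find $x$ with $\|x-x^\star\|_2\le1/2$, given that the solution satisfies $\|x^\star\|_2\le1$. In that case $\|x^\star\|_1\le\sqrt n$ and $\|b\|_\infty=O(\sqrt{\log n})$. The problem $\min_{\|x\|_1\le\sqrt n}\|Cx-b\|_\infty$ is a $2n\times2n$ game with value $0$ and entries $\pm(\pm\sqrt n\,C_{ij}-b_i)=O(\sqrt{\log n})$. A solution with gap $1/(2\kappa\sqrt n)$ has $\|Cx-b\|_2\le1/(2\kappa)$, and hence $\|x-x^\star\|_2\le1/2$.
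\end{proof}

With Theorem~\ref{thm:main}, this reduction gives time $\Ot(n^2\kappa)$, the bound of conjugate gradients on the normal equations. Lowering either exponent in the term $N^{3/4}L/\epsilon$ would improve that bound polynomially when $\kappa$ is a small power of $n$. We know of no such algorithm.

\appendix
\section{Standard results}\label{app}

Consider a process that follows a smooth flow between jumps, stopped while its state and its jump rates are bounded~\cite{Dav84}. The \emph{drift} of a smooth function of the state is its derivative along the flow plus the sum, over event types, of the rate times the change in the function. The function minus the integral of its drift is a martingale. We use this in Lemma~\ref{lem:calm}.

Let $\mathcal M$ be a compensated sum of jumps of magnitude at most $1$. Its \emph{predictable variation} $\langle\mathcal M\rangle$ is the time integral of the sum of rate times squared jump. Since $e^a\le1+a+a^2$ for $|a|\le1$, both processes $\exp(\pm\mathcal M-\langle\mathcal M\rangle)$ are supermartingales. If $\langle\mathcal M\rangle\le\gamma$ up to a stopping time, then at that time, for either sign,
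\begin{equation}\label{eq:bern}
\Pr[\pm\mathcal M\ge\ell]\le e^{\gamma-\ell}.
\end{equation}
The same bound holds for a sum of independent centered variables of magnitude at most $1$ and total variance at most $\gamma$.

If $b$ is a counting process with compensator $\Lambda$, then $\exp((1-1/e)\Lambda-b)$ is a supermartingale. Hence, at any bounded stopping time,
\begin{equation}\label{eq:count}
\Pr[b\le0.6\Lambda-\ell]\le e^{-\ell}.
\end{equation}

\end{document}
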